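\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bC}{\mathbf C}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Rea}{\operatorname{Re}}

\begin{document}

\title[Compactness without curvature bounds]{Compactness of Hamiltonian Stationary Lagrangian Submanifolds without Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a compactness theorem, in all dimensions and for any compatible metric on a symplectic manifold, for closed Hamiltonian stationary Lagrangian submanifolds which have bounded volume and whose Maslov indices are bounded by a multiple of length. In a monotone Hamiltonian isotopy class the volume bound alone suffices. The limit does not collapse, and its tangent cones are sums of special Lagrangian cones. We also prove a sharp isoperimetric inequality for closed Hamiltonian stationary Lagrangians in $\C^n$.
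\end{abstract}

\maketitle

\section{Introduction}

This paper studies limits of closed Hamiltonian stationary Lagrangian submanifolds when no curvature integral is assumed to be bounded.

Let $(M,\omega,J,g)$ be a symplectic manifold of dimension $2n\ge4$ with a compatible almost complex structure and metric. A Lagrangian immersion $F:L\to M$ with mean curvature vector $H$ has a mean curvature form $\alpha(X)=g(H,JX)$. Following Oh \cite{Oh1,Oh2}, it is Hamiltonian stationary Lagrangian (HSL) if its volume is critical under Hamiltonian variations, that is, if $d^*\alpha=0$.

Chen and Ma \cite{CM1} proved bubble tree compactness for HSL surfaces in K\"ahler surfaces under bounds on area and Willmore energy. In higher dimensions, the theorems of Chen and Warren \cite{CW} for $\C^n$ and of Chen and Ma \cite{CM2} for symplectic manifolds require bounds on the volume and on $\int|A|^n$, where $A$ is the second fundamental form. For minimal submanifolds a volume bound already gives a good compactness theory, because of the monotonicity formula. HSL surfaces have a substitute for that formula on their Legendrian lifts \cite{SW,PR}, but it breaks down in higher dimensions \cite{Or}.

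We show that it is enough to control one number, which measures Maslov index per unit length.

\begin{dfn}
The \emph{Maslov slope} of $F$ is
\[
\Lambda(F)=\sup_\gamma\ \frac1{\operatorname{Length}(\gamma)}\int_\gamma\alpha ,
\]
where $\gamma$ runs over the nonconstant piecewise smooth loops in $L$.
\end{dfn}

In a Calabi--Yau manifold $\int_\gamma\alpha$ is $\pi$ times the Maslov index of $\gamma$. Clearly $\Lambda(F)\le\sup|H|$, so a bound on the slope is necessary for smooth convergence. The main theorem is the following.

\begin{thm}\label{main}
Let $F_k:L_k\to M$ be HSL immersions of closed connected $n$-manifolds, with images in a compact set $K$. Assume that $\Vol(F_k)\le V$ and $\Lambda(F_k)\le\Lambda$. Then $\int|H_k|^2\le\Lambda^2V$, and a subsequence has the following properties.
\begin{enumerate}
\item The $F_k$ converge to a nonzero integral Lagrangian varifold $\bV$, the volumes converge to its mass, and the images converge to its support $S$ in Hausdorff distance. There is $C=C(M,K,V,\Lambda)$ with
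\[
C^{-1}r^n\le\|\bV\|(B_r(p))\le Cr^n\qquad(p\in S,\ 0<r\le1).
\]
The varifold has generalized mean curvature $H_\infty\in L^2$, and
\[
\int g(H_\infty,J\nabla f)\,d\|\bV\|=0\qquad\text{for all }f\in C_c^\infty(M).
\]
\item Every tangent cone of $\bV$ is a finite sum of special Lagrangian cones. Outside a set of Hausdorff dimension at most $n-3$, which is empty if $n=2$, some tangent cone is a sum of planes.
\item If some tangent cone at $p$ is a plane of multiplicity one, then near $p$ the set $S$ is a smooth HSL submanifold, and the $F_k$ are eventually embeddings converging to it in $C^\infty$.
\end{enumerate}
\end{thm}

In particular, if all tangent cones have density less than $2$, the convergence is smooth off a closed set of dimension at most $n-3$. The topology of $L_k$ is unrestricted. The slope bound cannot be dropped: the tori $\mathbb S^1(1)\times\mathbb S^1(1/k)\subset\C^2$ collapse to a circle. The nonflat cones of Schoen and Wolfson \cite{SW} have infinite slope, and by (2) they do not occur in the limit.

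Call a Lagrangian \emph{monotone} if its Maslov class is a real multiple of its symplectic area class. We allow any sign, and also zero. This covers the monotone Lagrangians of Floer theory and the zero-Maslov Lagrangians in Calabi--Yau manifolds. For these the slope bound is automatic.

\begin{cor}\label{monotone}
Let $F_0:L\to M$ be a monotone Lagrangian immersion of a closed connected manifold. Theorem \ref{main} applies to every sequence of HSL immersions which are Hamiltonian isotopic to $F_0$, lie in a compact set and have bounded volume.
\end{cor}

For oriented surfaces in a complete K\"ahler surface, such a sequence therefore converges in the sense of bubble trees by \cite[Theorem 1.1]{CM1}, with no assumption on the Willmore energy.

\vspace{.2cm}

Theorem \ref{main} gives a lower bound for the volume. In $\C^n$ we find the sharp one. Let $\omega_n$ be the volume of the unit ball in $\R^n$, and put
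\[
Q_n(r)=\{e^{it}x:\ t\in\R,\ x\in\R^n,\ |x|=r\}\cong(\mathbb S^1\times\mathbb S^{n-1})/\mathbb Z_2 .
\]
This is a monotone HSL submanifold with volume $n\pi\omega_nr^n$, Maslov number $n$ and least positive action $\pi r^2/2$. For $n=2$ it is the Clifford torus. It is Hamiltonian stable by work of Amarzaya and Ohnita (see \cite{JLS}).

\begin{thm}\label{sharp}
Let $F:L\to\C^n$ be an HSL immersion of a closed connected manifold, orientable or not, with Maslov number $N$. Then $N\ge1$ and
\begin{equation}\label{sob}
\int_L|H|^2\ \ge\ n^2\,(N\pi\omega_n)^{2/n}\,\Vol(F)^{1-2/n}.
\end{equation}
Equality implies that $F$ covers some $Q_n(r)$, up to a unitary map and a translation.
\end{thm}

\begin{cor}\label{isop}
Let $L\subset\C^n$ be a closed connected embedded monotone HSL submanifold with least positive action $\pi r^2/2$. Then
\[
\Vol(L)\ge\Vol(Q_n(r)),
\]
with equality only if $L$ is congruent to $Q_n(r)$. In particular, up to congruence, $Q_n(r)$ is the unique critical point of least volume in its Hamiltonian isotopy class.
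\end{cor}

This is the sharp form, for monotone critical points, of Viterbo's inequality between volume and action \cite{V}. For tori in $\C^2$ it is due to Anciaux \cite{An}. Corollary \ref{isop} falls short of Oh's minimization problem \cite{Oh2}, since it compares $Q_n(r)$ only with stationary competitors. We do not prove that the infimum of volume in the class is attained.

\vspace{.2cm}

The proofs draw on several sources. Weighting a Gaussian integral by a function of the Lagrangian angle, and splitting a blow-up by the values of that angle, are ideas from mean curvature flow \cite{EH,N}. For HSL graphs, Bhattacharya, Orriols and Skorobogatova \cite{BOS} obtain almost monotonicity and special Lagrangian tangent cones. Ding \cite{D} studies Hamiltonian stationary currents in Ricci-flat K\"ahler manifolds. Here there is in general no real-valued angle. We replace it by a Lipschitz function $\theta$ with $|\alpha-d\theta|\le\Lambda$, and the main point is an a priori bound for the oscillation of $\theta$. The proof of (3) follows White \cite{W2}. Theorem \ref{sharp} uses the action function which Lee and Yeon \cite{LY} introduced for surfaces in their proof of the Lagrangian Willmore conjecture. We combine its $n$-dimensional version with Almgren's isoperimetric inequality and the constancy of the flux of $\alpha$.

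Section \ref{s2} collects background and reduces Corollary \ref{monotone} to Theorem \ref{main}. Section \ref{s3} contains the a priori estimates, and Section \ref{s4} the proof of Theorem \ref{main}. Theorem \ref{sharp} and Corollary \ref{isop} are proved in Section \ref{s5}.

\section{Background}\label{s2}

\subsection{The Lagrangian angle}
We use the convention $\omega(X,Y)=g(JX,Y)$, so that $H=J\alpha^\sharp$. If $L$ is closed and $F$ is HSL, then
\begin{equation}\label{weak}
\int_L\langle\alpha,du\rangle=0\qquad\text{for all Lipschitz }u:L\to\R .
\end{equation}

Let $D=\nabla-\frac12J\nabla J$, which preserves $g$ and $J$. Let $\Omega$ be a local complex volume form, normalized to have modulus one on unitary frames, and write $D\Omega=ia\otimes\Omega$. For an orthonormal frame $e_j$ of $L$, set $\Omega(e_1,\dots,e_n)=e^{i\beta}$. Then $e^{2i\beta}$ is a smooth function of the point and the tangent plane, and
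\[
d\beta(X)=a(X)+\sum_jg(D_Xe_j,Je_j).
\]
The symmetry of the second fundamental form and the identity $g(X,Je_j)=0$ give
\[
g(\nabla_Xe_j,Je_j)=g(\nabla_{e_j}X,Je_j)=g(\nabla_{e_j}e_j,JX)-g(X,(\nabla_{e_j}J)e_j).
\]
Therefore
\begin{equation}\label{angle}
\sigma:=d\beta-a=\alpha+\tau ,
\end{equation}
where $\tau$ is built from $\nabla J$ and depends smoothly on the point and the tangent plane only. The forms $\sigma$ on $L$ and $\varrho=-da$ on $M$ do not depend on $\Omega$, and $d\sigma=F^*\varrho$. In $\C^n$ we have $\alpha=d\beta$.

\subsection{The Maslov slope}

\begin{lem}\label{theta}
If $L$ is closed and connected and $\Lambda(F)\le\Lambda$, there is a Lipschitz function $\theta$ on $L$ such that $\eta:=\alpha-d\theta$ satisfies $|\eta|\le\Lambda$ almost everywhere.
\end{lem}

\begin{proof}
This is the usual construction of weak KAM theory. Fix $x_0\in L$. Let $\theta(x)$ be the supremum of $\int_c\alpha-\Lambda\operatorname{Length}(c)$ over paths $c$ from $x_0$ to $x$. It is finite, as one sees by closing $c$ up with a fixed path. For any path $c$ from $x$ to $y$, concatenation with $c$ and with its reverse gives
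\[
\Big|\theta(y)-\theta(x)-\int_c\alpha\Big|\le\Lambda\operatorname{Length}(c).
\]
The lemma follows.
\end{proof}

The Maslov index of a surface $u$ with boundary on $L$ is $\frac1\pi(\int_{\partial u}\sigma-\int_u\varrho)$. By the relative de Rham theorem, $F_0$ is thus monotone exactly when there are $c\in\R$ and a $1$-form $\eta_0$ on $M$ such that
\begin{equation}\label{mon}
\varrho=c\,\omega+d\eta_0,\qquad \sigma-F_0^*\eta_0\ \text{ is exact}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{monotone}]
Let $\hat F:[0,1]\times L\to M$ be a Hamiltonian isotopy from $F_0$ to $F_1$. The angles of the immersions $F_t$ define a $1$-form $\hat\sigma=d\beta-\hat F^*a$ on $[0,1]\times L$, and $d(\hat\sigma-\hat F^*\eta_0)=c\,\hat F^*\omega$. For every loop $\gamma$, the integral of $\hat F^*\omega$ over $[0,1]\times\gamma$ vanishes. So \eqref{mon} holds for $F_1$ with the same $\eta_0$. If $F_1(L)\subset K$, then \eqref{angle} gives
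\[
\Lambda(F_1)\le\sup_K|\eta_0|+\sup_K|\tau|.\qedhere
\]
\end{proof}

\subsection{Varifolds}
We embed a neighbourhood of $K$ isometrically in $\R^m$ and use Euclidean balls. We write $A_e$ and $H_e$ for the second fundamental form and mean curvature of $L$ in $\R^m$. Then $|H_e-H|\le C$.

We use the following facts; see \cite{Al,Si}. Integral varifolds with locally bounded masses and first variations subconverge to an integral varifold. A stationary integral varifold on which $x^\perp=0$ almost everywhere is a cone. For a nonzero stationary integral cone $\bC$, the densities satisfy $\Theta(\bC,0)\ge1$ and $\Theta(\bC,y)\le\Theta(\bC,0)$, with equality in the latter exactly when $\bC$ is invariant under translation along $\R y$. A \emph{special Lagrangian cone} is a conical integral cycle calibrated by $\Rea(e^{-ib}\Omega)$ for some constant $b$ \cite{HL}.

We also use Almgren's stratification in the abstract form of White \cite[Section 2]{W1}.

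\begin{thm}\label{strat}
Let $f:\R^m\to[0,\infty)$ be upper semicontinuous. For each $p$ with $f(p)>0$, let $\mathcal G(p)$ be a family of dilation invariant upper semicontinuous functions $h$ with $0\le h\le h(0)=f(p)$, such that $E(h)=\{h=h(0)\}$ is a linear subspace along which $h$ is translation invariant. Suppose that every sequence $r_j\to0$ has a subsequence for which some $h\in\mathcal G(p)$ satisfies
\[
\limsup_j f(p+r_jy_j)\le h(y)\qquad\text{whenever }y_j\to y .
\]
Then the set of $p$ with $f(p)>0$ and $\dim E(h)\le d$ for all $h\in\mathcal G(p)$ has Hausdorff dimension at most $d$.
\end{thm}

\section{Oscillation Bound and Monotonicity}\label{s3}

In this section $F:L\to M$ is an HSL immersion of a closed connected manifold, with $F(L)\subset K$, $\Vol(F)\le V$ and $\Lambda(F)\le\Lambda$. We write $\alpha=d\theta+\eta$ as in Lemma \ref{theta}. Constants depend only on $M,K,V,\Lambda$. Note that
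\begin{equation}\label{He}
|H_e|\le|d\theta|+C .
\end{equation}

\begin{lem}\label{energy}
We have $\int|H|^2\le\Lambda^2\Vol(F)$. For every continuous $\chi:\R\to[0,\infty)$,
\begin{equation}\label{cac}
\int_L\chi(\theta)\,|d\theta|\le\Lambda\int_L\chi(\theta).
\end{equation}
\end{lem}

\begin{proof}
Taking $u=\theta$ in \eqref{weak} gives $\int|\alpha|^2=\int\langle\alpha,\eta\rangle\le\Lambda\int|\alpha|$. Taking $u=X(\theta)$ with $X'=\chi$ gives $\int\chi(\theta)|d\theta|^2\le\Lambda\int\chi(\theta)|d\theta|$. Both claims now follow from the Cauchy--Schwarz inequality.
\end{proof}

No Poincar\'e inequality is available on $L$. The oscillation of $\theta$ is controlled instead by showing that each of its values uses up a definite amount of volume.

\begin{prop}\label{osc}
$\max\theta-\min\theta\le C$.
\end{prop}

\begin{proof}
The Michael--Simon inequality \cite{MS} says that
\[
\Big(\int_Lu^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le C\int_L\big(|du|+u|H_e|\big)
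\]
for Lipschitz $u\ge0$. Apply it to $u=\chi(\theta)$, where $\chi\ge0$ is $C^1$. By \eqref{He}, and by \eqref{cac} for both $\chi$ and $|\chi'|$, the right side is at most $C\int(|\chi'|+\chi)(\theta)$.

Fix $t\in\theta(L)$ and put $v(r)=\Vol\{|\theta-t|<r\}$. Choosing for $\chi$ a cutoff function, we obtain
\[
v(r)^{\frac{n-1}n}\le C\delta^{-1}v(r+\delta)\qquad(0<\delta\le1).
\]
So the numbers $v_j=v(\frac12+2^{-j-1})$ satisfy $v_{j+1}\le(C2^jv_j)^{n/(n-1)}$. By De Giorgi's iteration there is $c_0>0$ such that $v_0\le c_0$ forces $v_j\to0$. This would give $v(\frac12)=0$, which is impossible because $\theta$ is continuous and takes the value $t$. Hence $v(1)>c_0$.

Since $L$ is connected, $\theta(L)$ is an interval. Apply the last bound to values of $t$ spaced $2$ apart. It follows that the interval has length at most $2V/c_0$.
\end{proof}

From now on we normalize $\theta$ so that $|\theta|\le C_0$. For $p\in\R^m$, $s>0$ and $|c|\le C_0$, set
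\[
\rho_{p,s}=(4\pi s)^{-n/2}e^{-|x-p|^2/4s},\qquad \xi=\frac{(x-p)^\perp}{2s},
\]
and
\[
I(s;p,c)=\int_L\cosh(\theta-c)\,\rho_{p,s},\qquad
\mathcal D(s;p)=\int_L\big(|d\theta|^2+|\xi|^2\big)\rho_{p,s}.
\]

\begin{prop}\label{mono}
We have $I(s;p,c)\le C$ for all $s>0$. There is a constant $C_1$ such that
\begin{equation}\label{monof}
\frac{d}{ds}\Big(I(s;p,c)+C_1\sqrt s\Big)\ge\frac14\,\mathcal D(s;p)\qquad(0<s\le1).
\end{equation}
\end{prop}

\begin{proof}
Write $\rho=\rho_{p,s}$, $\phi=\cosh(\theta-c)$ and $\psi=\sinh(\theta-c)$. From $\Delta|x-p|^2=2n+2\langle H_e,x-p\rangle$ we get
\[
\partial_s\rho=\Delta\rho+\big(\langle H_e,\xi\rangle+|\xi|^2\big)\rho .
\]
Hence
\[
I'=\int\phi\rho\big(\langle H_e,\xi\rangle+|\xi|^2\big)-\int\psi\langle d\theta,d\rho\rangle .
\]
Equation \eqref{weak} with $u=\psi\rho$ reads
\[
-\int\psi\langle d\theta,d\rho\rangle=\int\phi\rho\big(|d\theta|^2+\langle\eta,d\theta\rangle\big)+\int\psi\langle\eta,d\rho\rangle .
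\]
By \eqref{He},
\begin{align*}
|d\theta|^2+\langle\eta,d\theta\rangle+\langle H_e,\xi\rangle+|\xi|^2
&\ge|d\theta|^2-|d\theta||\xi|+|\xi|^2-C(|d\theta|+|\xi|)\\
&\ge\tfrac14\big(|d\theta|^2+|\xi|^2\big)-C .
\end{align*}
Also $|\psi|\le\phi$, $\phi\ge1$, and $\rho+|d\rho|\le Cs^{-1/2}\rho_{p,2s}$ for $s\le1$. Altogether,
\begin{equation}\label{pre}
I'(s)\ge\tfrac14\mathcal D(s)-C_2s^{-1/2}I(2s)\qquad(0<s\le1).
\end{equation}

Choose $s_0\le1$ with $2C_2\sqrt{s_0}\le\frac12$. For $s\ge s_0$, Proposition \ref{osc} and the volume bound give $I(s)\le C$. For $s<s_0$, let $Z=\sup_{[s,2s_0]}I$. Integrating \eqref{pre} gives $I(t)\le I(s_0)+Z/2$ for $t\in[s,s_0]$. Hence $Z\le2\sup_{[s_0,2s_0]}I\le C$. Inserting this bound in \eqref{pre} proves \eqref{monof}.
\end{proof}

\begin{cor}\label{ahlfors}
We have $\Vol(F^{-1}B_r(p))\le Cr^n$ for all $p$ and $r$. If $p\in F(L)$ and $r\le1$, then $\Vol(F^{-1}B_r(p))\ge C^{-1}r^n$.
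\end{cor}

\begin{proof}
The upper bound follows from $I(r^2;p,0)\le C$. If $p\in F(L)$, then
\begin{equation}\label{atzero}
\lim_{s\to0}I(s;p,c)\ge1,
\end{equation}
so $I(s)\ge\frac12$ for $s\le(2C_1)^{-2}$. The part of $I(s)$ coming from $|x-p|>R\sqrt s$ is at most $2^{n/2}e^{-R^2/8}I(2s)$. This is less than $\frac14$ for a fixed large $R$. Since $\theta$ is bounded, $\Vol(F^{-1}B_{R\sqrt s}(p))\ge C^{-1}s^{n/2}$.
\end{proof}

The last estimate upgrades a curvature bound to bounds on all derivatives.

\begin{lem}\label{schauder}
Dilate $F(L)$ by a factor $\lambda\ge1$. Suppose that a piece of it is the graph of a map $w$ over a fixed disc, with a bound on $\|w\|_{C^2}$. Then on a smaller disc $w$ is bounded in every $C^l$, independently of $\lambda$ and $F$.
\end{lem}

\begin{proof}
By \eqref{angle}, $\alpha=d\beta+\zeta$, where $\zeta$ is a smooth function of the point and the tangent plane. Its derivatives stay bounded under the dilation. Subtracting a constant, we may assume that $\beta$ is bounded in $C^1$. It solves
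\[
\partial_a\big(\sqrt{\det g}\,g^{ab}(\partial_b\beta+\zeta_b)\big)=0,
\]
with $g^{ab}$ and $\zeta_b$ bounded in $C^{0,1}$. By \cite[Theorem 8.32]{GT}, $\beta$ is bounded in $C^{1,1/2}$ in the interior. So $H=J\alpha^\sharp$ and $H_e$ are bounded in $C^{0,1/2}$. The quantity $g^{ab}\partial_{ab}w$ is a smooth function of $H_e$ and $Dw$, so the Schauder estimates bound $w$ in $C^{2,1/2}$. In the same way, a bound for $w$ in $C^{l,1/2}$ bounds $\beta$ in $C^{l,1/2}$, and then $w$ in $C^{l+1,1/2}$.
\end{proof}

\section{Varifold Convergence: Proof of Theorem \ref{main}}\label{s4}

The bound on $\int|H_k|^2$ is contained in Lemma \ref{energy}. We divide the rest of the proof into five steps. The Gaussian tails below are uniformly small by Corollary \ref{ahlfors}, so Gaussian integrals pass to weak limits.

\vspace{.2cm}

\noindent{\bf Step 1} - {\it The limit.}
Let $\bW_k$ be the push-forward of the volume measure of $L_k$ under the map recording position, tangent plane and $\theta_k\in[-C_0,C_0]$. After passing to a subsequence, $\bW_k\to\bW$ weakly. Forgetting $\theta$ gives a varifold $\bV$. Its mass is $\lim\Vol(F_k)$, because $K$ is compact. It is integral by the compactness theorem, and its planes are Lagrangian because this is a closed condition.

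For a vector field $X$ on $M$, the inequality $|\delta\bV_k(X)|\le\Lambda\sqrt V\,\|X\|_{L^2}$ passes to the limit. So $H_\infty\in L^2$. The identity $\delta\bV_k(J\nabla f)=0$ also passes to the limit. Corollary \ref{ahlfors} gives the Hausdorff convergence and the two mass bounds. This proves (1).

Let $I_\infty(s;p,c)=\int\cosh(\theta-c)\rho_{p,s}\,d\bW=\lim_kI_k(s;p,c)$. By \eqref{monof}, $I_\infty+C_1\sqrt s$ is nondecreasing on $(0,1]$. Hence
\[
f(p):=\lim_{s\to0}I_\infty(s;p,0)=\inf_{0<s\le1}\big(I_\infty(s;p,0)+C_1\sqrt s\big)
\]
exists and is upper semicontinuous. It is positive exactly on $S$.

\vspace{.2cm}

\noindent{\bf Step 2} - {\it Blow-up.}
Let $p\in S$ and $r_j\to0$. Along a subsequence, the rescalings of $\bW$ by $x\mapsto(x-p)/r_j$ converge to a measure $\bW_\infty$. Let $\bC$ be its underlying varifold. Every tangent cone of $\bV$ at $p$ arises in this way.

Choose $k_j$ so large that the rescalings $\Sigma_j$ of $F_{k_j}$, together with $\theta_{k_j}$, also converge to $\bW_\infty$, and so that $|I_{k_j}-I_\infty|(s;p,0)\le1/j$ for $s=r_j^2$ and $s=2r_j^2$. Since $I_\infty(s;p,0)$ has a limit as $s\to0$, \eqref{monof} gives
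\[
\int_{r_j^2}^{2r_j^2}\mathcal D_{k_j}(s;p)\,ds\to0 .
\]
After rescaling, $|H_e|\le|d\theta|+Cr_j$, and $|d\beta|\le|d\theta|+Cr_j$ by \eqref{angle}. Thus, for every $R$,
\begin{equation}\label{small}
\int_{\Sigma_j\cap B_R}\big(|d\theta|^2+|d\beta|^2+|H_e|^2+|x^\perp|^2\big)\to0 .
\end{equation}
In particular $\bC$ is a stationary integral Lagrangian cone in $T_pM$.

\vspace{.2cm}

\noindent{\bf Step 3} - {\it Splitting the cone.}
Let $u_j$ denote either $\theta$ or $e^{2i\beta}$ on $\Sigma_j$. In both cases the pairs $(\Sigma_j,u_j)$ converge to a measure $\mathbf U$ determined by $\bW_\infty$. We claim that
\begin{equation}\label{split}
\mathbf U=\sum_{i=1}^l\bC_i\otimes\delta_{b_i},
\end{equation}
where the $\bC_i$ are nonzero stationary integral cones with sum $\bC$.

By \eqref{small} we may pass to a subsequence with $\int_{\Sigma_j\cap B_j}|du_j|\le2^{-j}$. By the coarea formula, for almost every value $t$ the $(n-1)$-volume of $\{u_j=t\}\cap B_j$ tends to zero. Call such a $t$ good if moreover $\mathbf U$ gives no mass to $\{u=t\}$.

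Let $E$ be an interval or arc with good endpoints. The integral varifolds $\Sigma_j\cap\{u_j\in E\}$ have first variations tending to zero locally. They converge to the part of $\mathbf U$ over $E$. This part is therefore stationary and integral, and it is a cone because $x^\perp=0$. If it is nonzero, its density at the origin is at least one. So at most $\Theta(\bC,0)$ disjoint sets $E$ carry mass. Hence $\mathbf U$ is carried by finitely many values, which is \eqref{split}.

Now take $u_j=e^{2i\beta}$ and write $b_i=e^{2i\beta_i}$. Let $E$ be a short arc with good endpoints which contains $b_i$ and no other value in \eqref{split}. Orient $\Sigma_j\cap\{u_j\in E\}$ so that $\Rea(e^{-i\beta_i}\Omega)>0$. These are integral currents whose boundary masses tend to zero locally. So they subconverge to an integral cycle $T$ with $\|T\|\le\|\bC_i\|$. For every test function $\chi\ge0$,
\[
T\big(\chi\Rea(e^{-i\beta_i}\Omega_p)\big)=\lim_j\int_{\Sigma_j\cap\{u_j\in E\}}\chi\cos(\beta-\beta_i)=\|\bC_i\|(\chi).
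\]
Thus $\|T\|=\|\bC_i\|$ and $T$ is calibrated. This proves the first assertion of (2).

\vspace{.2cm}

\noindent{\bf Step 4} - {\it Dimension reduction.}
Use \eqref{split} with $u_j=\theta$, and put
\[
h(y)=\sum_i\cosh(b_i)\,\Theta(\bC_i,y).
\]
Then $h(0)=f(p)$. The set $E(h)$ is the subspace along which every $\bC_i$ is translation invariant. If $y_j\to y$, monotonicity gives, for each $t>0$,
\[
\limsup_jf(p+r_jy_j)\le\lim_jI_\infty(tr_j^2;\,p+r_jy_j,0)=\int\cosh(\theta)\,\rho_{y,t}\,d\bW_\infty .
\]
The right side tends to $h(y)$ as $t\to0$. So Theorem \ref{strat} applies. Outside a set of dimension at most $n-3$, some tangent cone $\bC$ is invariant under a subspace $E$ of dimension $n-2$. For $n=2$ this holds at every point, with $E=0$.

The special Lagrangian summands of $\bC$ are defined by a condition on the tangent plane, so they are also invariant under $E$. Each is therefore $E\times\bC'$, where $\bC'$ is a special Lagrangian cone in $(E\oplus JE)^\perp\cong\C^2$. Such a cone is a holomorphic cone for a rotated complex structure \cite{HL}, and hence a sum of planes. This completes the proof of (2).

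\vspace{.2cm}

\noindent{\bf Step 5} - {\it Smooth convergence.}
Suppose that $\bC$ is a plane of multiplicity one. Then \eqref{split} for $u_j=\theta$ has a single term, with value $c$ say, and $I_\infty(r_j^2;p,c)\to1$. So for each $\varepsilon>0$ there are $s_\varepsilon,\delta_\varepsilon>0$ and $k_\varepsilon$ such that
\[
I_k(s_\varepsilon;q,c)+C_1\sqrt{s_\varepsilon}<1+\varepsilon\qquad(|q-p|<\delta_\varepsilon,\ k\ge k_\varepsilon).
\]
For these $q$ and $k$, \eqref{monof} and \eqref{atzero} give
\begin{gather}
\int_{L_k}\rho_{q,s}\le1+\varepsilon\qquad\text{for }s\le s_\varepsilon,\label{one}\\
\int_0^{s_\varepsilon}\mathcal D_k(s;q)\,ds\le4\varepsilon\qquad\text{if }q\in F_k(L_k).\label{diss}
\end{gather}

We claim that $|A_e|$ is bounded on $F_k^{-1}(B_\delta(p))$ for some $\delta>0$, uniformly in $k$. Suppose not. Put $\varepsilon=1/j$ and $\delta_j=\min(\delta_\varepsilon,1)$. Let $x_j$ maximize
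\[
(\delta_j-|F_k-p|)\,|A_e|\qquad\text{on }F_k^{-1}(B_{\delta_j}(p)).
\]
Here $k=k_j\ge k_\varepsilon$ is chosen so that the maximum $m_j$ satisfies $m_j\ge j$ and $m_j^2s_\varepsilon\ge2$. Dilate about $q_j=F_{k_j}(x_j)$ by $\lambda_j=|A_e|(x_j)\ge m_j$.

After the dilation, $|A_e|(x_j)=1$ and $|A_e|\le2$ in the ball of radius $m_j/2$. So a neighbourhood of $x_j$ is a graph over a fixed disc in its tangent plane. By Lemma \ref{schauder}, these graphs subconverge smoothly to the graph of a map $w$ with $w(0)=0$ and $|A_e|(0)=1$.

Apply \eqref{diss} with $q=q_j$ on the interval $[\lambda_j^{-2},2\lambda_j^{-2}]$. It shows that $x^\perp=0$ on the limit graph. So $w$ is homogeneous of degree one. Being smooth, it is linear. This contradicts $|A_e|(0)=1$ and proves the claim.

By the claim, every sheet of $F_k$ passing sufficiently close to $p$ is a nearly flat graph over a disc of fixed size. Two such sheets would contradict \eqref{one} with $\varepsilon=\frac12$, so there is exactly one. Lemma \ref{schauder} now gives $C^\infty$ convergence, and the limit satisfies $d^*\alpha=0$. This proves (3) and finishes the proof of Theorem \ref{main}. \qed

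\section{Hamiltonian Stationary Lagrangians in $\C^n$}\label{s5}

We use Almgren's theorem \cite{Alm}. Every compactly supported integral $(n-1)$-cycle $\Gamma$ in Euclidean space bounds an integral current $T$ with
\begin{equation}\label{alm}
\mathbf M(T)\le\omega_n\Big(\frac{\mathbf M(\Gamma)}{n\omega_n}\Big)^{\frac n{n-1}} .
\end{equation}
If $\Gamma\ne0$ and equality holds for a mass minimizing $T$, then $\Gamma$ is a round sphere of multiplicity one and $T$ is the flat disc it bounds.

\begin{proof}[Proof of Theorem \ref{sharp}]
The periods of $\alpha=d\beta$ form the group $N\pi\mathbb Z$. If $N=0$, then $\beta$ is a harmonic function on $L$. Then $F$ is minimal, which is impossible in $\C^n$. So $N\ge1$.

Let $\tilde L$ be the infinite cyclic cover on which $\beta$ is real-valued. Orient it by $F^*\Omega=e^{i\beta}d\mathrm{vol}$, where $\Omega=dz_1\wedge\dots\wedge dz_n$. The function $\beta$ is proper and harmonic. The deck generator adds $N\pi$ to $\beta$ and multiplies the orientation by $(-1)^N$. Below, a bar denotes the average in $s$ over a period, and we put $v=\Vol(F)/N\pi$.

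For a regular value $s$, let $\gamma_s=\{\beta=s\}$, oriented as the boundary of $\{\beta<s\}$. Define
\[
\ell(s)=|\gamma_s|,\qquad w(s)=\int_{\gamma_s}\frac1{|H|},\qquad e=\int_{\gamma_s}|H| .
\]
Since $|H|=|\nabla\beta|$ and $\beta$ is harmonic, the flux $e$ is independent of $s$. The coarea formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{cs}
\int_L|H|^2=N\pi e,\qquad \overline w\le v,\qquad \ell^2\le e\,w .
\end{equation}

The form $\vartheta=\frac1n\iota_x\Omega$ satisfies $d\vartheta=\Omega$. Set
\[
G(s)=ie^{-is}\int_{\gamma_s}F^*\vartheta ,
\]
which is $N\pi$-periodic. Let $\nu$ be the push-forward of the volume measure of $\tilde L$ under $\beta$. By Stokes' theorem, the distributional derivative of $\int_{\gamma_s}F^*\vartheta$ is $e^{is}\nu$. Hence
\begin{equation}\label{ode}
dG=i\nu-iG\,ds .
\end{equation}
Integrating over a period gives $\overline G=v$.

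Let $T_s$ be a mass minimizing filling of $F_*\gamma_s$. Then $|G(s)|=|T_s(\Omega)|\le\mathbf M(T_s)$, and $\mathbf M(F_*\gamma_s)\le\ell(s)$. With $q=2-2/n\ge1$, \eqref{alm} and \eqref{cs} give
\[
n^2\omega_n^{2/n}|G|^q\le\ell^2\le e\,w .
\]
By Jensen's inequality,
\begin{equation}\label{chain}
n^2\omega_n^{2/n}v^q\le n^2\omega_n^{2/n}\,\overline{|G|^q}\le e\,\overline w\le e\,v .
\end{equation}
Thus $e\ge n^2\omega_n^{2/n}v^{1-2/n}$, which is \eqref{sob}.

Suppose that equality holds. Then $\overline{|G|}=\overline G$, so $G$ is real. The real part of \eqref{ode} shows that $G\equiv v$. Write $v=\omega_nr^n$. For almost every $s$, equality in the steps above gives two facts:
\begin{itemize}
\item $F$ maps $\gamma_s$ with multiplicity one onto a round sphere of radius $r$, which bounds a flat disc $T_s$ on which $\Omega=-ie^{is}d\mathrm{vol}$;
\item $|H|$ is constant on $\gamma_s$, and $w(s)=v$.
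\end{itemize}
So $|H|=\ell/w=n/r$ on these levels. They carry all of the volume, since $\overline w=v$. Hence $|H|\equiv n/r$ by continuity.

Let $c(s)$ be the barycentre of $F|_{\gamma_s}$. It is smooth in $s$, and for almost every $s$ it is the centre of the sphere. For such $s$, the disc $T_s$ is special Lagrangian, with outer conormal $\mathbf n=(F-c(s))/r$. The tangent plane of $L$ is Lagrangian and contains that of $\gamma_s$. So $dF(\nabla\beta/|\nabla\beta|)$ is a unit complex multiple of $\mathbf n$. Comparing the phases $e^{is}$ and $-ie^{is}$ shows that it equals $i\mathbf n$. Therefore $Y=\nabla\beta/|\nabla\beta|^2$ satisfies
\[
dF(Y)=\frac in\big(F-c(s)\big),
\]
and by continuity this holds everywhere.

The field $Y$ is divergence free and has constant length. So its flow carries the levels $\gamma_s$ to one another and preserves their measures. Averaging the last equation over $\gamma_s$ gives $c'=0$. Hence $F(\gamma_{s+t})-c=e^{it/n}(F(\gamma_s)-c)$. The image of $F$ is therefore congruent to $Q_n(r)$. As an immersion of a closed manifold onto it, $F$ is a covering.
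\end{proof}

\begin{proof}[Proof of Corollary \ref{isop}]
Let $\lambda=\frac12\iota_x\omega$ and $a=\pi r^2/2$. Monotonicity means that $\lambda-\frac a{N\pi}\alpha$ is exact on $L$. The next identity goes back to Minicozzi \cite{Mi} for surfaces. Using $\Delta|x|^2=2n+2\langle H,x\rangle$, $H=J\alpha^\sharp$ and \eqref{weak}, we find
\[
n\Vol(L)=-\int_L\langle H,x\rangle=2\int_L\langle\alpha,\lambda\rangle=\frac{2a}{N\pi}\int_L|H|^2=\frac{r^2}{N}\int_L|H|^2 .
\]
Substituting this in \eqref{sob} gives
\[
\Vol(L)\ge\Big(\frac nN\Big)^{\frac n2-1}n\pi\omega_nr^n .
\]
A closed embedded monotone Lagrangian in $\C^n$ has $N\le n$ by \cite{Oh3}. Hence $\Vol(L)\ge n\pi\omega_nr^n$.

If equality holds, then it holds in \eqref{sob}. So $L$ is congruent to some $Q_n(r')$, and $r'=r$ by comparing volumes. The last assertion follows because Hamiltonian isotopies preserve embeddedness, the action class and the Maslov class.
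\end{proof}

\end{document}
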